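\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\op}{{\operatorname{op}}}
\newcommand{\htens}{\mathbin{\overline{\otimes}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\UU}{\mathscr{U}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bet}{\beta^{(2)}}
\newcommand{\twoone}{\operatorname{II}_1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\BAR}{Bar}
\DeclareMathOperator{\spn}{span}

\title[Central sequences and $L^2$-Betti numbers]{Central sequences in von Neumann algebras and vanishing of $L^2$-Betti numbers}
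\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{von Neumann algebras, $L^2$-Betti numbers, McDuff factors, property Gamma.}
\subjclass[2020]{46L10, 46L57, 16E40}

\begin{document}

\begin{abstract}
We prove that all Connes--Shlyakhtenko $L^2$-Betti numbers vanish for the hyperfinite $\twoone$ factor and, more generally, for every McDuff factor. For a factor $M$ with property Gamma we prove that the first $L^2$-Betti number vanishes. Thus every derivation from $M$ into the operators affiliated with $M\htens M^\op$ is inner, with no continuity assumed. Both results come from a decomposition theorem that turns asymptotic commutation into finitely many exact algebraic relations.
\end{abstract}

\maketitle

\section{Introduction}

Connes and Shlyakhtenko \cite{CS} attached $L^2$-Betti numbers $\bet_n(M)$ to a tracial von Neumann algebra $M$ by means of its purely algebraic Hochschild homology. By a theorem of Thom \cite{Th}, $\bet_1(M)$ is zero exactly when every derivation from $M$ into the algebra $\UU$ of operators affiliated with $M\htens M^\op$ is inner. Thom also showed that all the numbers vanish when the center of $M$ is diffuse. For factors, the subsequent vanishing results assume that the derivation is continuous from the norm topology to the measure topology. Alekseev and Kyed \cite{AK} proved that such a derivation is also continuous for the measure topology on $M$, and deduced that it is inner for several classes of factors, including those with property Gamma. They asked whether norm continuity is itself automatic. Building on Alekseev's work on free group factors \cite{Al}, Popa and Vaes \cite{PV} then proved that continuous derivations are inner for every finite von Neumann algebra. Very recently, Huang, Kudaybergenov, Sukochev and Yan \cite{HKSY} showed that continuity is not automatic in general: $\bet_1(L\FF_n)=\infty$ for $2\leqslant n<\infty$. They also proved that $\bet_1(M)\in\{0,\infty\}$ for every $\twoone$ factor with separable predual. To our knowledge, the value $0$ has not been established for any such factor, and no value has been computed in any degree $n\geqslant 2$. This includes the hyperfinite factor $R$.

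In this paper we prove that
\[
\bet_n(N\htens R)=0\quad\text{for all } n\geqslant 0
\]
and every tracial von Neumann algebra $N$ (Theorem \ref{mcduff-thm}). This determines all the $L^2$-Betti numbers of $R$ and of every McDuff factor, and it leads to vanishing for diffuse amenable von Neumann algebras (Corollary \ref{amenable-cor}). In degree one we go further and prove that $\bet_1(M)=0$ for every $\twoone$ factor with property Gamma (Theorem \ref{gamma-thm}). For these factors the continuity hypothesis can therefore be deleted from the main theorems of \cite{AK} and \cite{PV} (Corollary \ref{continuity-cor}). We do not determine the higher $L^2$-Betti numbers of factors that have property Gamma but are not McDuff; see Remark \ref{open-rem}.

Approximation arguments say nothing about a discontinuous cocycle, so we need exact relations. They are supplied by Theorem \ref{decomp-thm}. Given enough central sequences, it writes an element as a sum of eight products $bac$, where $b$ and $c$ lie in a prescribed hyperfinite subfactor and $a$ commutes with a diffuse subalgebra of that subfactor. To reach higher degrees we apply this in several commuting subfactors and use a K\"unneth type argument.

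\section{Preliminaries}

This section collects the facts about affiliated operators and $L^2$-homology that we use. Throughout, $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$. Algebras and subalgebras are unital, and $\odot$ is the algebraic tensor product. A \emph{symmetry} is a selfadjoint unitary.

\subsection{Non-commutative integration}
We write $\MM$ for the algebra of operators affiliated with $M$, and $\UU$ for the one belonging to $M\htens M^\op$. The latter contains commuting copies of $\MM$ and $\MM^\op$. The spaces $L^p(M,\tau)$ are subspaces of $\MM$ \cite{Ne}, and by H\"older's inequality
\[
\Ar:=\bigcap_{1\leqslant p<\infty}L^p(M,\tau)
\]
is a $*$-algebra with $M\subset\Ar\subset\MM$. The norms $\|\cdot\|_p$ increase with $p$, and a series that converges absolutely in each of them converges in $\Ar$. For a linear map $T\colon\Ar\to\Ar$ we let $\|T\|$ be the least constant with $\|Tx\|_p\leqslant\|T\|\|x\|_p$ for all $x$ and all $p<\infty$. The trace preserving conditional expectation onto a von Neumann subalgebra $P\subset M$ extends to a $P$-bimodule map on $\Ar$ of norm one.

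A selfadjoint $h\in M$ is \emph{diffuse} if its distribution has no atoms. In that case the diagonal is a null set for the product of this distribution with itself. Hence
\[
\Delta_h:=h\otimes 1-1\otimes h^\op
\]
has trivial kernel and is invertible in $\UU$. This observation also underlies the arguments in \cite[Section 6]{Th} and \cite[Section 4]{AK}.

\subsection{$L^2$-homology and $L^2$-cohomology}
Let $A\subset\MM$ be a $*$-subalgebra. We denote by $H_n(A,\UU)$ its Hochschild homology for the bimodule structure
\[
x\cdot\xi\cdot y=\xi\,(y\otimes x^\op),
\]
and by $H^n(A,\UU)$ its Hochschild cohomology for the structure $x\cdot\xi\cdot y=(x\otimes y^\op)\xi$. No continuity is imposed on cochains. In particular, a derivation is a linear map with
\[
\delta(xy)=(x\otimes 1)\delta(y)+(1\otimes y^\op)\delta(x),
\]
and the inner derivations are the maps $\delta_\xi(x)=(x\otimes 1-1\otimes x^\op)\xi$. By \cite[Section 3]{Th} the ring $\UU$ is von Neumann regular,
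\begin{equation}\label{duality}
H^n(A,\UU)\cong\Hom_\UU\big(H_n(A,\UU),\UU\big),
\end{equation}
and $\bet_n(M)=\dim_\UU H_n(M,\UU)$ is zero if and only if $H^n(M,\UU)=0$.

Our decomposition takes place in $\Ar$, and the following standard fact lets us return to $M$. For part (ii) see also \cite[Theorem 4.5]{Th}.

\begin{Lemma}\label{ore-lem}\quad
\begin{enumerate}
\item[(i)] The map $H_n(M,\UU)\to H_n(\Ar,\UU)$ is injective for every $n$.
\item[(ii)] Every derivation $M\to\UU$ extends to a derivation $\Ar\to\UU$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The algebra $\MM$ is the left and right Ore localization of $M$ at its non-zero-divisors; see \cite[Proposition 2.1]{Re}. So it is flat over $M$ on either side, and $\MM\odot_M\MM=\MM$. If $\BAR(M)$ is the bar resolution, then $\MM\odot_M\BAR(M)\odot_M\MM$ is therefore a free bimodule resolution of $\MM$, and its inclusion into $\BAR(\MM)$ is a homotopy equivalence. Hence the natural maps
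\[
H_n(M,\UU)\to H_n(\MM,\UU)\quad\text{and}\quad H^1(\MM,\UU)\to H^1(M,\UU)
\]
are bijective. The first factors through $H_n(\Ar,\UU)$, which gives (i). The second gives (ii), because inner derivations extend.
\end{proof}

\section{Making the commutation exact}

In this section we prove the decomposition theorem. The following notion covers the central sequences of both McDuff factors and factors with property Gamma.

\begin{Def}
A \emph{tower} in $M$ is a sequence of pairs $C_i\subset B_i$, $i\in\NN$, of $*$-subalgebras of $M$ with these properties:
\begin{itemize}
\item the $B_i$ commute with each other;
\item $B_i\cong\mathbb M_2(\CC)$ is generated by two anticommuting symmetries $z_i$ and $s_i$;
\item $C_i$ is either $B_i$ or $\spn\{1,z_i\}$.
\end{itemize}
For $I\subset\NN$, let $B_I$ and $C_I$ be the von Neumann algebras generated by the $B_i$, respectively the $C_i$, with $i\in I$. Let $E_I$ be the conditional expectation onto $C_I'\cap M$. An element $x\in\Ar$ is \emph{adapted} to the tower if
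\[
\lim_{n\to\infty}\|x-E_{[n,\infty)}x\|_p=0\quad\text{for all } p<\infty.
\]
\end{Def}

If $J=\{j_1<j_2<\cdots\}$ is infinite, then $C_J$ contains the diffuse element $\sum_n2^{-n}z_{j_n}$. If $J\subset[n,\infty)$, then $E_JE_{[n,\infty)}=E_{[n,\infty)}$, and so
\begin{equation}\label{tail-eq}
\|x-E_Jx\|_p\leqslant 2\|x-E_{[n,\infty)}x\|_p.
\end{equation}
We call a map $\Ar\to\Ar$ \emph{elementary over $I$} if it is a finite sum of maps $x\mapsto bxc$ with $b,c\in B_I$. For finite $J$ the map $E_J$ is elementary over $J$, since it is an average over a finite group of unitaries. In general $E_J$ is the pointwise $L^2$-limit of the maps $E_{J\cap[1,n]}$. Let $\mathcal E_I$ be the algebra generated by the elementary maps over $I$ and the $E_J$ with $J\subset I$. It follows that $\mathcal E_I$ and $\mathcal E_{I'}$ commute when $I\cap I'=\emptyset$. In particular, $\mathcal E_I$ consists of $B_{I^c}$-bimodule maps, where $I^c=\NN\setminus I$.

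\begin{Thm}\label{decomp-thm}
Fix a tower in $M$, a finite set $X\subset\Ar$ of adapted elements and an infinite set $I\subset\NN$. Put $\DD=\spn B_{I^c}XB_{I^c}$. Then there are elements $b_l,c_l\in B_I$, infinite sets $J_l\subset I$ and $B_{I^c}$-bimodule maps $T_l\colon\DD\to\Ar$, for $l=1,\dots,8$, such that for all $x\in\DD$
\[
x=\sum_{l=1}^8b_l\,T_l(x)\,c_l\qquad\text{and}\qquad T_l(x)\text{ commutes with }C_{J_l}.
\]
\end{Thm}

We prepare the proof with two lemmas. The first recovers an element that commutes with one finite part of the tower from an element that commutes with another. As in the study of generators \cite{Sh}, the idea is to store many matrix entries in a single operator. What matters here is that the number of terms in \eqref{step-eq} does not depend on $F$.

\begin{Lemma}\label{step-lem}
Let $F,G\subset\NN$ be disjoint finite sets with $|F|=f$ and $|G|=f+2^f$. There are contractions $u_1,u_2,v_1,v_2\in B_{F\cup G}$ and a map $S$, elementary over $F\cup G$ and with $\|S\|\leqslant 4^f$, such that the following holds. If $w\in\Ar$ commutes with $C_G$, then $Sw$ commutes with $B_F$ and
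\begin{equation}\label{step-eq}
w=[Sw,u_1]\,v_1+[Sw,u_2]\,v_2.
\end{equation}
\end{Lemma}

\begin{proof}
Put $d=2^f$ and write $G=G'\sqcup\{i_1,\dots,i_d\}$ with $|G'|=f$. Abbreviate $\hat z_j=z_{i_j}$ and $\hat s_j=s_{i_j}$. Choose matrix units $(e_{jk})_{j,k=1}^d$ for $B_F$ and $(e'_{jk})_{j,k=1}^d$ for $B_{G'}$, with $e'_{jj}\in C_{G'}$. The flip $\sigma=\sum_{j,k}e_{jk}e'_{kj}$ is a symmetry. It satisfies $\sigma e'_{jk}\sigma=e_{jk}$ and commutes with all $\hat z_j$. Define
\[
w_j=\sum_{k=1}^de_{kj}\,\sigma w\sigma\,e_{jk},\qquad Sw=\sum_{j=1}^dw_j\hat s_j.
\]
Then $\|S\|\leqslant d^2$. Each $w_j$ commutes with $B_F$, and hence so does $a:=Sw$.

Suppose that $w$ commutes with $C_G$. Then $\sigma w\sigma$ commutes with every $e_{jj}$ and every $\hat z_k$. Consequently $\sum_je_{jj}w_j=\sigma w\sigma$, and each $w_j$ commutes with every $\hat z_k$. Put
\[
Z=\sum_je_{jj}\hat z_j,\qquad Y=\tfrac12\sum_je_{jj}\hat z_j\hat s_j.
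\]
Since $\hat s_j$ anticommutes with $\hat z_j$ and commutes with the other $\hat z_k$, we get
\[
[a,Z]=\sum_{j,k}e_{kk}w_j[\hat s_j,\hat z_k]=2\sum_je_{jj}w_j\hat s_j\hat z_j,
\]
and therefore $[a,Z]Y=\sigma w\sigma$. The Leibniz rule now gives
\[
w=\sigma[a,Z]Y\sigma=[a,\sigma Z]\,Y\sigma-[a,\sigma]\,ZY\sigma.
\]
So we may take $u_1=\sigma Z$, $v_1=Y\sigma$, $u_2=\sigma$ and $v_2=-ZY\sigma$.
\end{proof}

The second lemma combines infinitely many expressions of the form \eqref{step-eq} into a single map with four terms.

\begin{Lemma}\label{sum-lem}
For $n\geqslant 1$ and $l=1,2$, let $u_{n,l},v_{n,l}\in B_I$ have norm at most $\theta_n$, where $\sum_n\theta_n\leqslant 1$. There is a map $L(a)=\sum_{l=1}^4b_lac_l$ with $b_l,c_l\in B_I$ such that
\[
\Big\|L(a)-\sum_{l=1}^2[a,u_{n,l}]\,v_{n,l}\Big\|_p\leqslant 12\,\|a\|_p\sum_{k>n}\theta_k
\]
for all $n$ and $p$, whenever $a\in\Ar$ commutes with all $u_{k,l}$ and $v_{k,l}$ with $k<n$.
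\end{Lemma}

\begin{proof}
For $0\leqslant n\leqslant\infty$ consider the norm convergent sums
\[
U_{n,l}=\sum_{k\leqslant n}u_{k,l},\qquad V_{n,l}=\sum_{k\leqslant n}v_{k,l},\qquad W_n=\sum_{l=1}^2\sum_{k\leqslant n}u_{k,l}V_{k-1,l},
\]
and put
\[
L_n(a)=\sum_{l=1}^2[a,U_{n,l}]\,V_{n,l}-[a,W_n].
\]
The map $L:=L_\infty$ has the required form, because
\[
L(a)=a\Big(\sum_{l}U_{\infty,l}V_{\infty,l}-W_\infty\Big)+W_\infty a-\sum_lU_{\infty,l}\,a\,V_{\infty,l}.
\]
Let $\eps=\sum_{k>n}\theta_k$. The elements $U_{n,l}$ and $V_{n,l}$ are contractions within distance $\eps$ of their limits, and $\|W_\infty-W_n\|\leqslant 2\eps$. Hence $\|L-L_n\|\leqslant 12\eps$.

If $a$ is as in the statement, then $[a,U_{n,l}]=[a,u_{n,l}]$ and $[a,W_n]=\sum_l[a,u_{n,l}]V_{n-1,l}$. So $L_n(a)=\sum_l[a,u_{n,l}]v_{n,l}$, and the estimate follows.
\end{proof}

The two lemmas give a map $L$ with very accurate approximate right inverses, but the norms of these inverses tend to infinity. To obtain an exact solution we use two such maps, built on disjoint parts of the tower, and let them act at alternating scales. The device is similar to the one by which Erd\H{o}s \cite{Er} wrote every real number as a sum of two Liouville numbers.

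\begin{proof}[Proof of Theorem \ref{decomp-thm}]
We first fix some constants that do not depend on $X$. Put $f_1=f_2=0$ and $\theta_1=\frac12$, and for $t\geqslant 1$ let
\[
f_{t+2}=2f_t+2^{f_t}+1,\qquad\kappa_t=4^{f_t}\theta_t^{-2},\qquad\theta_{t+1}=2^{-t}\theta_t\kappa_t^{-2}.
\]
Then $1\leqslant\kappa_t\leqslant\kappa_{t+1}$ and $\theta_{t+1}\leqslant\theta_t/2$, and
\begin{equation}\label{const-eq}
\theta_{t+2}\,\kappa_t\,\kappa_{t+1}\leqslant 2^{-t-1}.
\end{equation}

The elements of $X$ are adapted and $I$ is infinite. We can therefore choose, recursively, integers $n_1<n_2<\cdots$ and sets
\[
H_t=G_t\sqcup\{j_t\}\subset I\cap[n_t,n_{t+1}),\qquad|G_t|=f_t+2^{f_t},
\]
in such a way that
\begin{equation}\label{choice-eq}
\|x-E_{[n_t,\infty)}x\|_p\leqslant 2^{-t}/\kappa_{t+1}\quad\text{for }x\in X\text{ and }p\leqslant t.
\end{equation}
Put
\[
F_t=H_{t-2}\cup H_{t-4}\cup\cdots,\qquad K_t=H_t\cup H_{t+2}\cup H_{t+4}\cup\cdots,
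\]
so that $F_1=F_2=\emptyset$ and $|F_t|=f_t$. For a parity $\nu\in\{0,1\}$, let $I^\nu$ be the union of the $H_t$ with $t\equiv\nu$ modulo $2$, and let $J^\nu=\{j_t\mid t\equiv\nu\}$.

Apply Lemma \ref{step-lem} to $F_t$ and $G_t$, obtaining $u_{t,l}$, $v_{t,l}$ and $S_t$. Put
\[
A_t=\theta_t^{-2}S_tE_{K_t},\qquad\text{so that}\qquad\|A_t\|\leqslant\kappa_t.
\]
Let $t\equiv\nu$ and $x\in\Ar$. Since $G_t\subset K_t$, the lemma shows that $A_tx$ commutes with $B_{F_t}$ and that
\begin{equation}\label{At-eq}
\sum_{l=1}^2[A_tx,\theta_tu_{t,l}]\,\theta_tv_{t,l}=E_{K_t}x.
\end{equation}
Moreover, $A_tx$ commutes with $C_{J^\nu}$. To see this, let $s\equiv\nu$. If $s<t$, then $j_s\in F_t$. If $s\geqslant t$, then $j_s\in K_t\setminus(F_t\cup G_t)$, so $C_{j_s}$ commutes both with $E_{K_t}x$ and with the coefficients of $S_t$.

Next apply Lemma \ref{sum-lem} to the sequence $(\theta_tu_{t,l},\theta_tv_{t,l})_{t\equiv\nu}$ in $B_{I^\nu}$, and call the resulting map $L^\nu$. Put
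\[
P_t=L^\nu A_t\in\mathcal E_{I^\nu}\qquad(t\equiv\nu).
\]
As $I^0$ and $I^1$ are disjoint, $P_t$ commutes with $P_{t+1}$. For $s<t$ with $s\equiv t$, the elements $u_{s,l}$ and $v_{s,l}$ lie in $B_{F_t}$ and hence commute with $A_tx$. Thus Lemma \ref{sum-lem}, \eqref{At-eq} and \eqref{const-eq} give
\[
\|P_t-E_{K_t}\|\leqslant 24\,\theta_{t+2}\,\kappa_t\leqslant 12\cdot 2^{-t}/\kappa_{t+1}.
\]
In particular $\|P_t\|\leqslant 7$. Together with \eqref{tail-eq} and \eqref{choice-eq}, this shows that for each $x\in X$ and $p<\infty$ there is a constant $c=c(x,p)$ with
\begin{equation}\label{Pt-eq}
\|x-P_tx\|_p\leqslant c\,2^{-t}/\kappa_{t+1}\quad\text{for all }t\geqslant 1.
\end{equation}
Since $P_t$ is a $B_{I^c}$-bimodule map, the same is true for each $x\in\DD$.

Finally, put $P_0=0$ and define
\[
T^\nu x=\sum_{t\geqslant 1,\ t\equiv\nu}A_t(P_{t+1}-P_{t-1})x\qquad(x\in\DD).
\]
By \eqref{Pt-eq}, the term with index $t\geqslant 2$ has $p$-norm at most
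\[
c\,\kappa_t\Big(\frac{2^{-t-1}}{\kappa_{t+2}}+\frac{2^{-t+1}}{\kappa_t}\Big)\leqslant 3c\,2^{-t}.
\]
So the series converges in $\Ar$. It defines a $B_{I^c}$-bimodule map whose range commutes with $C_{J^\nu}$. Because $P_tP_{t-1}=P_{t-1}P_t$, the following sum telescopes:
\[
L^0T^0x+L^1T^1x=\lim_{n\to\infty}\sum_{t=1}^nP_t(P_{t+1}-P_{t-1})x=\lim_{n\to\infty}P_nP_{n+1}x=x.
\]
The last equality uses \eqref{Pt-eq} and $\|P_n\|\leqslant 7$. Writing out the four terms of each of $L^0$ and $L^1$ completes the proof.
\end{proof}

\section{The algebraic $L^2$-Betti numbers}

We now derive the vanishing results, beginning with two lemmas of a purely algebraic nature. A product of $k$ infinite groups has vanishing $L^2$-Betti numbers below degree $k$, by the K\"unneth formula of Cheeger and Gromov \cite{CG}. The first lemma is a version of this principle for coefficients that need not split as a tensor product.

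\begin{Lemma}\label{kunneth-lem}
Let $\Lambda=\Lambda_1\odot\dots\odot\Lambda_k$ be a tensor product of algebras, let $V$ be a $\Lambda$-bimodule and put $\Gamma_i=\bigodot_{j\neq i}\Lambda_j$. Assume that for each $i$ and each finitely generated $\Gamma_i$-subbimodule $V_0\subset V$ there are finitely many $q_l\in\Lambda_i$ and $\Gamma_i$-bimodule maps $\varphi_l\colon V_0\to V$ with
\begin{equation}\label{comm-eq}
v=\sum_l\big(\varphi_l(v)\,q_l-q_l\,\varphi_l(v)\big)\quad\text{for all }v\in V_0.
\end{equation}
Then $H_n(\Lambda,V)=0$ for $n<k$.
\end{Lemma}

\begin{proof}
The tensor product of the complexes $\BAR(\Lambda_i)$ is a free resolution of $\Lambda$. So $H_*(\Lambda,V)$ is the homology of the total complex of
\[
V\odot\Lambda_1^{\odot n_1}\odot\dots\odot\Lambda_k^{\odot n_k}\qquad(n_1,\dots,n_k\geqslant 0),
\]
where the differential $\partial_i$ in direction $i$ is the Hochschild boundary of $\Lambda_i$. The \emph{support} of a chain is the set of multidegrees in which it has a non-zero component. We claim that, for any $i$, a cycle $c$ is homologous to a cycle whose support is contained in that of $c$ and in the set $\{n_i\geqslant 1\}$. Applying this for $i=1,\dots,k$ in turn gives a cycle supported where all $n_i\geqslant 1$. In total degree less than $k$ such a cycle is zero, so the claim implies the lemma.

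Reordering the factors only changes signs, so we may take $i=1$. The total differential is $\partial=\partial_1+(-1)^{n_1}\partial'$, where $\partial'$ commutes with $\partial_1$ and uses only the $\Gamma_1$-bimodule structure of $V$. Decompose $c=c^0+c^1+\cdots$ according to the value of $n_1$. Since $c$ is a cycle,
\[
\partial'c^0+\partial_1c^1=0.
\]
Choose a finitely generated $\Gamma_1$-subbimodule $V_0\subset V$ such that $c^0$ lies in
\[
\bigoplus_{n_2,\dots,n_k}V_0\odot\Lambda_2^{\odot n_2}\odot\dots\odot\Lambda_k^{\odot n_k}.
\]
This space is invariant under $\partial'$, so it also contains $\partial_1c^1$. Define a map on it by $\eta(v\otimes y)=\sum_l\varphi_l(v)\otimes q_l\otimes y$. Then $\partial_1\eta$ is the identity by \eqref{comm-eq}, and $\eta\partial'=\partial'\eta$ because the $\varphi_l$ are $\Gamma_1$-bimodule maps. Therefore
\[
c-\partial\eta c^0=c-c^0+\eta\partial'c^0=c-c^0-\eta\partial_1c^1.
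\]
The map $\partial_1$ lowers $n_1$ by one, $\eta$ raises it by one, and neither changes the other degrees. Hence the support of $\eta\partial_1c^1$ is contained in that of $c^1$, and the claim follows.
\end{proof}

The second lemma is a change of rings argument of a standard kind, stated so that no flatness is needed. Let $Q\to A$ be a homomorphism of algebras and let $W$ be an $A$-bimodule. For $r\geqslant 0$ we number the tensor factors of $W\odot A^{\odot r}$ by $0,1,\dots,r$ and read these indices modulo $r+1$. Let $\lambda_j(q)$ and $\rho_j(q)$ be the left and the right action of $q\in Q$ on factor $j$. We make $W\odot A^{\odot r}$ into a $Q^{\odot(r+1)}$-bimodule by letting copy $j$ of $Q$ act on the right through $\rho_j$ and on the left through $\lambda_{j+1}$.

\begin{Lemma}\label{rings-lem}
If $H_n(Q^{\odot(r+1)},W\odot A^{\odot r})=0$ for all $r\geqslant 0$ and all $n<k$, then $H_n(A,W)=0$ for all $n<k$.
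\end{Lemma}

\begin{proof}
Consider the complex $Z=A\odot_Q\BAR(Q)\odot_QA$, whose terms $Z_m=A\odot Q^{\odot m}\odot A$ are free $A$-bimodules. Let
\[
\mathcal T=A\oplus Z\oplus(Z\odot_AZ)\oplus\cdots
\]
be its tensor algebra over $A$, graded by placing $A$ in degree $0$ and $Z_m$ in degree $m+1$. Let $\partial$ be the graded derivation of $\mathcal T$ that is zero on $A$, is the multiplication map $A\odot A\to A$ on $Z_0$, and is the differential of $Z$ on $Z_m$ for $m\geqslant 1$. Then $\partial^2$ is a derivation vanishing on the generators, so $\partial^2=0$. The element $e=1\otimes 1\in Z_0$ satisfies $\partial e=1$, so every cycle $y$ equals $\partial(ey)$. Thus $\mathcal T$ is exact, and $\mathcal T_{\geqslant 1}$ is a free bimodule resolution of $\mathcal T_0=A$. It follows that $H_n(A,W)$ is the homology of $W\odot_{A\odot A^\op}\mathcal T_{\geqslant 1}$ in degree $n+1$.

Filter this complex by the number of tensor factors $Z$. The filtration is finite in each degree. The subquotient with $r+1$ factors is
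\[
\bigoplus_{m_0,\dots,m_r}W\odot Q^{\odot m_0}\odot A\odot Q^{\odot m_1}\odot\dots\odot A\odot Q^{\odot m_r},
\]
with the bar differential acting on each of the $r+1$ strings of $Q$'s. Up to signs and a shift of degree by $r+1$, this is the complex that computes $H_*(Q^{\odot(r+1)},W\odot A^{\odot r})$ from the resolution $\BAR(Q)^{\odot(r+1)}$. Its homology in degree $n+1$ is therefore $H_{n-r}(Q^{\odot(r+1)},W\odot A^{\odot r})$. For $n<k$ all these groups vanish, and hence so does $H_n(A,W)$.
\end{proof}

\subsection{The case of McDuff factors}
A $\twoone$ factor $M$ is \emph{McDuff} if $M\cong M\htens R$. The next theorem applies to all such factors, and $N=\CC$ gives $R$ itself.

\begin{Thm}\label{mcduff-thm}
Let $N$ be a tracial von Neumann algebra and let $M=N\htens R$. Then $H_n(M,\UU)=0$ and $H^n(M,\UU)=0$ for every $n\geqslant 0$. In particular, $\bet_n(M)=0$ for every $n\geqslant 0$.
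\end{Thm}

\begin{proof}
Write $R$ as the infinite tensor product of algebras $B_i\cong\mathbb M_2(\CC)$ and consider the tower with $C_i=B_i$. The contraction $E_{[n,\infty)}$ fixes $N\odot B_{[1,n)}$, and the union of these algebras is dense in every $L^p(M)$ with $p<\infty$. So every element of $\Ar$ is adapted. We write $\Ar_J$ for the set of elements of $\Ar$ that commute with $B_J$.

By Lemma \ref{ore-lem} and \eqref{duality} it is enough to prove, for each $k$, that $H_n(\Ar,\UU)=0$ for $n<k$. Partition $\NN$ into infinite sets $I_1,\dots,I_k$. Put $Q_i=B_{I_i}$ and $Q=Q_1\odot\dots\odot Q_k$, and map $Q$ to $\Ar$ by multiplication. Fix $r\geqslant 0$ and put
\[
V=\UU\odot\Ar^{\odot r},\qquad\Lambda_i=Q_i^{\odot(r+1)}.
\]
By Lemma \ref{rings-lem} it suffices to verify the hypothesis of Lemma \ref{kunneth-lem} for these data.

So fix $i$ and a finitely generated $\Gamma_i$-subbimodule $V_0\subset V$. The space $\HH$ of $\Gamma_i$-bimodule maps $V_0\to V$ is a $\Lambda_i$-bimodule. For $\varphi,\psi\in\HH$ write $\varphi\sim\psi$ if $\varphi-\psi$ is a finite sum of commutators of elements of $\HH$ with elements of $\Lambda_i$. We must show that the inclusion $\iota\colon V_0\to V$ satisfies $\iota\sim 0$. By the definition of the bimodule structure,
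\begin{equation}\label{move-eq}
\rho_j(q)\varphi\sim\lambda_{j+1}(q)\varphi\qquad(q\in Q_i,\ \varphi\in\HH,\ 0\leqslant j\leqslant r).
\end{equation}

For $0\leqslant m\leqslant r$ and an infinite set $J\subset I_i$, say that $\varphi\in\HH$ has \emph{type} $(m,J)$ if its range lies in $\UU\odot\Ar_J^{\odot m}\odot\Ar^{\odot(r-m)}$. In that case $\lambda_j(q)\varphi=\rho_j(q)\varphi$ for $q\in B_J$ and $1\leqslant j\leqslant m$. Repeated use of \eqref{move-eq} then gives
\begin{equation}\label{slide-eq}
\rho_0(q)\varphi\sim\lambda_{m+1}(q)\varphi\qquad(q\in B_J).
\end{equation}
We prove by descending induction on $m$ that $\varphi\sim 0$ for every $J$ and every $\varphi$ of type $(m,J)$. This is enough, since $\iota$ has type $(0,I_i)$.

Let $m=r$. Choose a diffuse $h\in B_J$, and let $\psi$ be $\varphi$ followed by the map $\xi\mapsto\xi\Delta_h^{-1}$ on the factor $\UU$. Since $\Delta_h$ commutes with $Q_j\odot Q_j^\op$ for $j\neq i$, the map $\psi$ belongs to $\HH$, and it has type $(r,J)$. As $\lambda_{r+1}=\lambda_0$, relation \eqref{slide-eq} yields
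\[
\varphi=\rho_0(h)\psi-\lambda_0(h)\psi\sim 0.
\]

Now let $m<r$. The bimodule $V_0$ is finitely generated, and $Q_j\subset B_{J^c}$ for $j\neq i$. So there is a finite set $X\subset\Ar$ such that the range of $\varphi$ lies in
\[
\UU\odot\Ar_J^{\odot m}\odot\DD\odot\Ar^{\odot(r-m-1)},\qquad\DD=\spn B_{J^c}XB_{J^c}.
\]
Apply Theorem \ref{decomp-thm} to $X$ and the infinite set $J$. This gives $b_l,c_l\in B_J$, infinite sets $J_l\subset J$ and $B_{J^c}$-bimodule maps $T_l\colon\DD\to\Ar_{J_l}$. Let $\varphi_l$ be $\varphi$ followed by $T_l$ on factor $m+1$. Then $\varphi_l\in\HH$, and it has both type $(m,J)$ and type $(m+1,J_l)$. The map $\rho_{m+1}(c_l)\varphi_l$ still has type $(m,J)$. Using first \eqref{slide-eq} and then \eqref{move-eq}, we obtain
\begin{align*}
\varphi=\sum_l\lambda_{m+1}(b_l)\,\rho_{m+1}(c_l)\,\varphi_l
&\sim\sum_l\rho_0(b_l)\,\rho_{m+1}(c_l)\,\varphi_l\\
&=\sum_l\rho_{m+1}(c_l)\,\rho_0(b_l)\,\varphi_l
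\sim\sum_l\lambda_{m+2}(c_l)\,\rho_0(b_l)\,\varphi_l.
\end{align*}
Neither $\rho_0$ nor $\lambda_{m+2}$ acts on the factors $1,\dots,m+1$. So the $l$-th summand on the right has type $(m+1,J_l)$, and the induction hypothesis gives $\varphi\sim 0$.
\end{proof}

\subsection{Factors with property Gamma}
We use Dixmier's formulation \cite{Di}: a $\twoone$ factor $M$ has property Gamma if for every finite set $X\subset M$ and every $\eps>0$ there is a symmetry $z\in M$ of trace zero with $\|[z,x]\|_2\leqslant\eps$ for all $x\in X$. The next lemma is a simple case of the construction of Christensen, Pop, Sinclair and Smith \cite[Section 5]{CPSS}, and we give the short argument.

\begin{Lemma}\label{tower-lem}
Let $M$ be a $\twoone$ factor with property Gamma and let $X\subset M$ be finite. There is a tower in $M$ to which every element of $X$ is adapted.
\end{Lemma}

\begin{proof}
Suppose that $B_1,\dots,B_{n-1}$ have been chosen, and let $P$ be their relative commutant in $M$. It is a $\twoone$ factor. Let $\eps>0$, and take a trace zero symmetry $z$ that commutes up to $\eps$ in $2$-norm with $X$ and with a finite group of unitaries generating $B_{[1,n)}$. Averaging over this group gives a selfadjoint $y\in P$ with $\|z-y\|_2\leqslant\eps$.

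Write $y=z'|y|$ with a symmetry $z'\in P$. Since $\tau(zy)\leqslant\tau(|y|)=\tau(z'y)$, we have $\|z'-y\|_2\leqslant\|z-y\|_2$. Hence $\|z-z'\|_2\leqslant 2\eps$ and $|\tau(z')|\leqslant 2\eps$. Changing the sign of $z'$ on a suitable projection of trace at most $\eps$ gives a trace zero symmetry $z_n\in P$ with $\|z-z_n\|_2\leqslant 2\eps+2\sqrt\eps$. For $\eps$ small enough,
\[
\|[z_n,x]\|_2\leqslant 2^{-n}\quad\text{for all }x\in X.
\]
The two spectral projections of $z_n$ are equivalent in $P$, so $z_n$ anticommutes with some symmetry $s_n\in P$. Let $B_n$ be generated by $z_n$ and $s_n$, and put $C_n=\spn\{1,z_n\}$.

For $x\in X$ we have $E_{\{i\}}x=\frac12(x+z_ixz_i)$, and therefore
\[
\|x-E_{[n,\infty)}x\|_2\leqslant\sum_{i\geqslant n}\|x-E_{\{i\}}x\|_2\leqslant 2^{-n}.
\]
The elements $x-E_{[n,\infty)}x$ are bounded in operator norm, so they tend to zero in every $p$-norm with $p<\infty$.
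\end{proof}

\begin{Thm}\label{gamma-thm}
Let $M$ be a $\twoone$ factor with property Gamma. Then every derivation $\delta\colon M\to\UU$ is inner; that is, $\bet_1(M)=0$.
\end{Thm}

\begin{proof}
By Lemma \ref{ore-lem} we may regard $\delta$ as a derivation on $\Ar$. Fix a diffuse $h_0\in M$. After subtracting the inner derivation given by $\Delta_{h_0}^{-1}\delta(h_0)$, we may assume that $\delta(h_0)=0$. We show that $\delta(x)=0$ for every $x\in M$.

By Lemma \ref{tower-lem} there is a tower to which both $h_0$ and $x$ are adapted. Put $B=B_\NN\cong R$, and let $\UU_B\subset\UU$ be the algebra of operators affiliated with $B\htens B^\op$. It is von Neumann regular, so $\UU$ is flat over it. Theorem \ref{mcduff-thm} then gives
\[
H_1(B,\UU)=\UU\odot_{\UU_B}H_1(B,\UU_B)=0;
\]
compare \cite[Lemma 4.2]{AK}. By \eqref{duality} there is a $\xi\in\UU$ such that $\delta':=\delta-\delta_\xi$ vanishes on $B$. Thus $\delta'(bac)=(b\otimes c^\op)\delta'(a)$ for all $b,c\in B$ and $a\in\Ar$.

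Suppose that $a\in\Ar$ commutes with $C_J$ for some infinite $J$, and take a diffuse $h\in C_J$. Then $\Delta_h\delta'(a)=\delta'([h,a])=0$, so $\delta'(a)=0$. Theorem \ref{decomp-thm}, applied with $X=\{h_0,x\}$ and $I=\NN$, now shows that $\delta'(h_0)=\delta'(x)=0$. The first equation says that $\Delta_{h_0}\xi=\delta(h_0)=0$, so $\xi=0$. The second then says that $\delta(x)=0$.
\end{proof}

\subsection{Further remarks}
We close with two consequences and a comment on the scope of the method. The first consequence is that, for factors with property Gamma, all three parts of \cite[Theorem 3.1]{AK} hold for arbitrary derivations.

\begin{Cor}\label{continuity-cor}
Let $M$ be a $\twoone$ factor with property Gamma and let $A\subset M$ be a weakly dense $C^*$-subalgebra. Every derivation $A\to\UU$ is inner. In particular, it extends to a derivation $\MM\to\UU$ that is continuous for the measure topologies.
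\end{Cor}

\begin{proof}
The restriction map $H^1(M,\UU)\to H^1(A,\UU)$ is an isomorphism \cite[Theorem 4.5]{Th}, so the first statement follows from Theorem \ref{gamma-thm}. Inner derivations are defined on $\MM$, and they are measure continuous because multiplication is.
\end{proof}

This applies, for instance, to the infinite dimensional UHF algebras and to the irrational rotation algebras. The second consequence is a von Neumann algebraic counterpart of the Cheeger--Gromov theorem \cite{CG}, according to which all $L^2$-Betti numbers of an infinite amenable group are zero.

\begin{Cor}\label{amenable-cor}
If $M$ is diffuse and amenable with separable predual, then $\bet_n(M)=0$ for all $n\geqslant 0$. In particular, $\bet_n(L\Gamma)=\bet_n(\Gamma)=0$ for every countably infinite amenable group $\Gamma$.
\end{Cor}

\begin{proof}
Split $M$ into its parts of type I and type $\twoone$. The first has diffuse center, so its $L^2$-Betti numbers vanish by \cite[Theorem 2.2]{Th}. By Connes' theorem \cite{Co} and disintegration, the second has the form $Z\htens R$ with $Z$ abelian, so Theorem \ref{mcduff-thm} applies to it. The $L^2$-Betti numbers of a finite direct sum are weighted sums of those of the summands \cite[Proposition 2.5]{CS}.
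\end{proof}

\begin{Rem}\label{open-rem}
Theorem \ref{gamma-thm} does not extend to all $\twoone$ factors, since $\bet_1(L\FF_2)=\infty$ by \cite[Corollary 1.2]{HKSY}. Both values allowed by the dichotomy in \cite[Theorem 5.1]{HKSY} therefore occur.

We do not know whether property Gamma alone forces $\bet_n(M)=0$ for $n\geqslant 2$. In the proof of Theorem \ref{mcduff-thm}, the coefficients $b_l\in B_J$ are moved past the tensor factors that have already been treated. For the towers of Lemma \ref{tower-lem} those factors commute only with the abelian algebra $C_J$, so this step is not available.
\end{Rem}

\begin{thebibliography}{HKSY26}

\bibitem[AK11]{AK}
V.~Alekseev and D.~Kyed, \emph{Measure continuous derivations on von Neumann algebras and applications to $L^2$-cohomology}, arXiv:1110.6155.

\bibitem[Ale13]{Al}
V.~Alekseev, \emph{On the first continuous $L^2$-cohomology of free group factors}, arXiv:1312.5647.

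\bibitem[CG86]{CG}
J.~Cheeger and M.~Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology \textbf{25} (1986), 189--215.

\bibitem[Con76]{Co}
A.~Connes, \emph{Classification of injective factors}, Ann. of Math. (2) \textbf{104} (1976), 73--115.

\bibitem[CPSS03]{CPSS}
E.~Christensen, F.~Pop, A.~M.~Sinclair and R.~R.~Smith, \emph{Hochschild cohomology of factors with property $\Gamma$}, Ann. of Math. (2) \textbf{158} (2003), 635--659.

\bibitem[CS05]{CS}
A.~Connes and D.~Shlyakhtenko, \emph{$L^2$-homology for von Neumann algebras}, J. Reine Angew. Math. \textbf{586} (2005), 125--168.

\bibitem[Dix69]{Di}
J.~Dixmier, \emph{Quelques propri\'et\'es des suites centrales dans les facteurs de type $\mathrm{II}_1$}, Invent. Math. \textbf{7} (1969), 215--225.

\bibitem[Erd62]{Er}
P.~Erd\H{o}s, \emph{Representations of real numbers as sums and products of Liouville numbers}, Michigan Math. J. \textbf{9} (1962), 59--60.

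\bibitem[HKSY26]{HKSY}
J.~Huang, K.~Kudaybergenov, F.~Sukochev and B.~Yan, \emph{Algebraic derivations and the first $L^2$-cohomology of free group factors}, arXiv:2611.32121.

\bibitem[Nel74]{Ne}
E.~Nelson, \emph{Notes on non-commutative integration}, J. Funct. Anal. \textbf{15} (1974), 103--116.

\bibitem[PV14]{PV}
S.~Popa and S.~Vaes, \emph{Vanishing of the first continuous $L^2$-cohomology for $\mathrm{II}_1$ factors}, arXiv:1401.1186.

\bibitem[Rei01]{Re}
H.~Reich, \emph{On the $K$- and $L$-theory of the algebra of operators affiliated to a finite von Neumann algebra}, $K$-Theory \textbf{24} (2001), 303--326.

\bibitem[She05]{Sh}
J.~Shen, \emph{Singly generated $\mathrm{II}_1$ factors}, arXiv:math/0511327.

\bibitem[Tho08]{Th}
A.~Thom, \emph{$L^2$-cohomology for von Neumann algebras}, Geom. Funct. Anal. \textbf{18} (2008), 251--270.

\end{thebibliography}

\end{document}
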